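\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lm}[defn]{Lemma}
\newtheorem{pr}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal O}\newcommand{\HH}{\mathcal H}\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal E}\newcommand{\Sc}{\mathcal S}
\newcommand{\hp}{\mathfrak H}\newcommand{\PP}{\mathfrak P}\newcommand{\p}{\mathfrak p}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ord}{ord}
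\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{A $p$-adic Stark formula in the rank two setting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a $p$-adic Kronecker limit formula for ring class characters of quartic CM fields. At a completely split prime where the character is regular, the value of Katz's $p$-adic $L$-function is an explicit Euler factor, times a $2\times2$ determinant of $p$-adic logarithms of units, times the algebraic part of the complex leading term. We assume that the determinant is nonzero, and we show that this holds for at least two of the four CM types. The units are constructed from Borcherds products.
\end{abstract}

\tableofcontents

\section{Introduction}

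Let $E$ be a CM field of degree $2n$ with maximal totally real subfield $F$, and let
$$\chi:G_E\longrightarrow\Qb^\times$$
be a nontrivial character of finite order, cutting out a field $M$. We regard $\Qb$ as a subfield of $\C$, and we fix an odd prime $p$ and an embedding $\Qb\hookrightarrow\C_p$.

The Hecke $L$-function $L(\chi,s)$ has a zero of order $n$ at $s=0$. Stark \cite{Sta} conjectured that its leading coefficient $L^*(\chi,0)$ is an algebraic multiple of an $n\times n$ determinant of logarithms of units of $M$. Given a $p$-ordinary CM type, Katz \cite{K78} constructed a $p$-adic $L$-function $L_p$ of $E$, and $\chi$ lies outside its range of interpolation. The $p$-adic Stark conjecture says that, up to an Euler factor, $L_p(\chi)$ is the \emph{same} algebraic multiple of the determinant of $p$-adic logarithms. It belongs to the framework of Perrin-Riou \cite{PR}. Explicit forms of it, with Iwasawa-theoretic refinements, are due to B\"uy\"ukboduk and Sakamoto \cite[Conjecture 4.7]{BS} and to Maksoud \cite[Conjecture A]{Mak}.

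For $n=1$ the two statements are the limit formulas of Kronecker and of Katz \cite{K76}. Ferrara \cite{Fer} formulated a $p$-adic Stark conjecture for rank one characters of quadratic fields, and deduced its split imaginary case from Katz's formula. The recent work of Sano and Venjakob \cite{SV} extends Katz's formula, again over imaginary quadratic fields, and that of Radchenko and Wheeler \cite{RW} proves the algebraicity of rank one Stark numbers over real quadratic fields. In higher rank there is Colmez's residue formula \cite{Col} for totally real fields. There are also formulas at trivial zeros \cite{DKV,BH}, which express a derivative in terms of another $L$-value. For $n>1$ the basic obstacle has been the lack of a substitute for elliptic units. We know of no earlier case of the formula for $L_p(\chi)$ with $n>1$ and $\chi^2\neq1$, apart from those that reduce to smaller fields.

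This article treats $n=2$. From now on $E$ is a quartic CM field and $\chi$ is a \textbf{ring class character}, meaning that it is trivial on $\A_F^\times$. We assume $\chi^2\ne1$, and we put no restriction on the order or the conductor. The Artin map sends uniformizers to arithmetic Frobenius elements. The space
$$\UU=(\Qb\otimes\OO_M^\times)^{\chi^{-1}}$$
has dimension two. Let $\Sigma=\{\sigma_1,\sigma_2\}$ be a CM type and extend $\sigma_j$ to $w_j:M\to\Qb$. Define $\Qb$-linear maps by $\log_j(u)=\log|w_ju|^2$ and $\log_{p,j}(u)=\log_p(w_ju)$. For a basis $u_1,u_2$ of $\UU$ put
$$R_\infty(\chi)=\det(\log_ju_i),\qquad R_p(\chi)=\det(\log_{p,j}u_i).$$
Suppose that $p$ splits completely in $E$, and let $\PP_j$ be the prime determined by $\sigma_j$. Put
$$\EE(\chi)=\prod_{j=1}^2\big(1-\chi(\overline\PP_j)\big)\Big(1-\frac{\chi^{-1}(\PP_j)}p\Big),$$
where ramified primes contribute $1$. Let $L_p$ be Katz's function for $\Sigma$, and let $W_p(\chi)$ be the local root number in its interpolation formula (see Section \ref{katz}).

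\begin{thm}\label{main}
The number $L^*(\chi,0)/R_\infty(\chi)$ is algebraic. Suppose that $p$ splits completely in $E$, that the local characters $\chi_{\PP_1}^2$ and $\chi_{\PP_2}^2$ are nontrivial, and that $R_p(\chi)\neq0$. Then
\begin{equation}\label{maineq}
L_p(\chi)=W_p(\chi)\,\EE(\chi)\,\frac{L^*(\chi,0)}{R_\infty(\chi)}\,R_p(\chi).
\end{equation}
\end{thm}

The condition $R_p(\chi)\ne0$ is of Leopoldt type and is expected to hold always. Transcendence theory gives enough of it for the following statement.

\begin{cor}\label{maincor}
Suppose that $p$ splits completely in $E$ and that $\chi_\PP^2\neq1$ for all $\PP\mid p$. Then for at least two of the four CM types of $E$, formula \eqref{maineq} holds and $L_p(\chi)\ne0$.
\end{cor}

We do not prove \eqref{maineq} in the hypothetical case $R_p(\chi)=0$, and we do not study the Galois conjugates of $L^*(\chi,0)/R_\infty(\chi)$.

We now describe the proof. The number $L^*(\chi,0)$ is a cup product of two theta classes in the weight one coherent $H^1$ of a Hilbert modular surface. A modular curve carrying a modular function defines a class in the same group. In Section \ref{curves} we show that these classes span, and that their cup products are finite sums over CM points. In Section \ref{units} we show that their pairings with the theta classes are logarithms of units. This gives a formula of the shape
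$$\text{a finite sum over CM points}=\frac{\text{a determinant of logarithms of units}}{L^*(\chi,0)}.$$
The same construction works in the weights $(1-\kappa,1+\kappa)$ and $(1+\kappa,1-\kappa)$, where the $L$-value is critical. In Section \ref{padic} we let $\kappa$ tend to $0$ $p$-adically. Each CM point survives in exactly one of the two limits, and the two limits produce the two terms of the determinant $R_p(\chi)$.

Several ingredients come from earlier work. Horawa \cite{Hor} conjectured that Stark units govern the rational structure of weight one coherent cohomology. The link between weight one theta series and CM values of Borcherds products appears in \cite{DL,Ehl}, and for big CM points we use the method of Bruinier, Kudla and Yang \cite{BKY}; see \cite{Zha} for twisted values. The intersection formula is a coherent analogue of that of Hirzebruch and Zagier \cite{HZ}, and its $p$-adic splitting was suggested by higher Hida theory \cite{BP}. Lemma \ref{rigid} is in the spirit of the formal modularity theorem of \cite{BR}. The passage from derivatives to $p$-adic logarithms follows \cite{K76}.

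\section{Regulators and Katz's $p$-adic $L$-function}

\subsection{The regulators}

\begin{lm}\label{baker}
Each $\log_j$ is injective on $(\Qb\otimes M^\times)^{\chi^{-1}}$.
\end{lm}
\begin{proof}
Let $c\in\Gal(M/F)$ be complex conjugation for $w_j$. If $\log_ju=0$, then $(1+c)u=0$ by Baker's theorem \cite{Bak}. Since $cu$ lies in the $\chi$-eigenspace and $\chi\ne\chi^{-1}$, we get $u=0$.
\end{proof}

The next lemma reduces Corollary \ref{maincor} to Theorem \ref{main}. Roy's theorem is used in a similar way in \cite{Mak}.

\begin{lm}
We have $R_p(\chi)\ne0$ for at least two CM types.
\end{lm}
\begin{proof}
Form the $2\times4$ matrix $(\log_pwu_i)$, with one $w$ above each embedding of $E$. By Brumer's theorem \cite{Bru}, $\log_p$ is injective on $\Qb\otimes\overline\Z^\times$, so the rows are independent over $\Qb$. We have $\UU=\Hom_{G_\Q}(\Ind_E^\Q\chi^{-1},\Qb\otimes\overline\Z^\times)$. A $\Qb$-linear relation among the columns would therefore give a nonzero vector of $\Ind_E^\Q\chi^{-1}$ killed by all these homomorphisms. But $\Ind_E^F\chi^{-1}$ is irreducible and totally odd, so complex conjugation has trace zero on every constituent of $\Ind_E^\Q\chi^{-1}$. By Dirichlet's theorem every constituent occurs in the units. Hence the columns are independent as well.

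Roy's strong six exponentials theorem \cite{Roy} says that a $2\times3$ matrix of $\Qb$-linear forms in $p$-adic logarithms of algebraic numbers, with $\Qb$-independent rows and columns, has rank two. So each of the columns for $\sigma_1,\bar\sigma_1$ is proportional to at most one of the columns for $\sigma_2,\bar\sigma_2$.
\end{proof}

\subsection{Katz's $p$-adic $L$-function}\label{katz}

Put $\varrho=\sigma_1\sigma_2$. Fix a Hecke character $\mu$ of $E$, trivial on $\A_F^\times$, with $\mu((x))=\varrho(\bar x/x)$ for $x\equiv1$ modulo its conductor. Put $\chi_\kappa=\chi\mu^\kappa$. Throughout, $\kappa$ is either $0$ or $m!$ for a large integer $m$, and $\kappa\to0$ means $m\to\infty$. Thus $\mu^\kappa$ is unramified, and $c^\kappa\to1$ for every $c\in\C_p$ with $|c|=1$.

Put $\Lambda(\kappa)=\Gamma(\kappa)^2L(\chi_\kappa,0)$ for $\kappa>0$, and $\Lambda(0)=L^*(\chi,0)$. The root number of $\chi_\kappa$ is $1$ by \cite{FQ}. So there is a positive integer $A$, independent of $\kappa$, with
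\begin{equation}\label{fe}
\Lambda(\kappa)=A^{1/2}(2\pi)^{-2}(\kappa!)^2L(\chi_\kappa,1)\ne0\qquad(\kappa\ge0).
\end{equation}

Let $L_p$ be the function of Katz \cite{K78} and Hida--Tilouine \cite[Theorem II]{HT} whose tame conductor is that of $\chi$. We divide it by the fixed algebraic constant in front of its interpolation formula. Under any identification of $\C$ with $\C_p$ over $\Qb$, that formula reads
\begin{equation}\label{interp}
L_p(\chi_\kappa)=\Omega^\kappa\,W_p(\chi)\,\EE(\chi_\kappa)\,\Lambda(\kappa)\qquad(\kappa>0).
\end{equation}
Here $\Omega\in\C_p^\times$ collects the periods and all other factors that are $\kappa$th powers, and $W_p(\chi)\in\Qb^\times$ is a product of Gauss sums. We use only \eqref{interp} and the fact that $L_p(\chi_\kappa)$ is analytic in $\kappa$ near $0\in\Z_p$.

\section{Modular curves on a Hilbert modular surface}\label{curves}

\subsection{Conventions}

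Subscripts $1,2$ on elements of $F$ refer to $\sigma_1,\sigma_2$. For $z\in\hp^2$ put $y_j=\operatorname{Im}z_j$ and $e(\nu z)=e^{2\pi i(\nu_1z_1+\nu_2z_2)}$. We write $\nu\ge0$ if $\nu$ is zero or totally positive. Let $G_f=\SL_2(\A_{F,f})$ and $H_f=\SL_2(\A_{\Q,f})$. Let $B\subset\SL_2$ be the upper triangular group, with unipotent elements $n(b)$. Let $K\subset G_f$ be the principal congruence subgroup of level $N\ge3$, and let
$$Y=\SL_2(F)\backslash\hp^2\times G_f/K.$$
For an even integer $k$, a function or differential form has \textbf{type $k$} if
\begin{equation}\label{type}
f(\gamma z,\gamma g)=j(\gamma_1,z_1)^{1-k}j(\gamma_2,z_2)^{1+k}f(z,g)
\end{equation}
for $\gamma\in\SL_2(F)$. Let $\HH_k$ be the space of square integrable harmonic $(0,1)$-forms of type $k$. The Laplacian is the sum of its two nonnegative partial Laplacians. So $\HH_k$ is spanned by forms $fy_j^{|k|-1}d\bar z_j$, where $f$ is a cusp form of weight $|k|+1$ that is antiholomorphic in $z_j$ and holomorphic in the other variable. Here $j=1$ if $k>0$, $j=2$ if $k<0$, and both occur if $k=0$. The pairing $\langle\eta,\eta'\rangle=\int_Y\eta\wedge\eta'\wedge dz_1\wedge dz_2$ between $\HH_k$ and $\HH_{-k}$ is perfect.

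\begin{defn}
A \textbf{cycle} is an $\SL_2(\Q)$-invariant function $s(\tau,g)$ on $\hp\times G_f/K$ that is weakly holomorphic in $\tau$ and supported on finitely many double cosets $H_fgK$. It is \textbf{algebraic} if its Fourier coefficients are algebraic.
\end{defn}

Thus $s$ is a regular function on a finite union $C_s$ of open modular curves, which map to $Y$ through the diagonal $\hp\subset\hp^2$. For $\eta\in\HH_k$ define
$$P(s,\eta)=\int_{C_s}s\,\eta\wedge d\tau.$$
Near the cusps we integrate first over $\operatorname{Re}\tau$. The remaining integral converges absolutely, because the $n$th coefficient of $s$ is $e^{O(\sqrt n)}$.

\begin{defn}
A \textbf{formal expansion} of type $k$ is a family of formal series $W(z,g)=\sum_{\nu\ge0}W(\nu,g)e(\nu z)$, indexed by $g\in G_f/K$ and each supported on a lattice of $F$, that satisfies \eqref{type} for $\gamma\in B(F)$. Put
$$\Res(s,W)=\sum_{g\in B(\Q)\backslash G_f/K}\operatorname{width}(g)\cdot\big(\text{constant term of }s(\tau,g)W((\tau,\tau),g)\big).$$
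A cycle $s$ is \textbf{$k$-balanced} if $\Res(s,W)=0$ for every such $W$.
\end{defn}

Being balanced is a linear condition defined over $\Qb$. We let a Hecke operator $A$ act on cycles by transposition, so that $P(As,\eta)=P(s,A\eta)$. The same identity holds for $\Res$, so Hecke operators preserve balanced cycles.

\subsection{The intersection formula}

Suppose that $C_s$ and $C_{s'}$ have no cusp of $Y$ in common. A pair of points $(\tau,g)\in C_s$ and $(\tau',g')\in C_{s'}$ with the same image in $Y$ gives $\gamma\in\SL_2(F)$ with $\gamma_1\tau'=\gamma_2\tau'=\tau$ and $\gamma g'K=gK$. Put $\lambda=j(\gamma_2,\tau')/j(\gamma_1,\tau')$. The curves have no common component, so $\gamma_1^{-1}\gamma_2\neq\pm1$. This matrix fixes $\tau'$, and therefore
\begin{equation}\label{trace}
\lambda+\lambda^{-1}=\tr(\gamma_1^{-1}\gamma_2)\in\Q,\qquad\lambda\ne\pm1.
\end{equation}
Its traceless part is a multiple of a rational matrix, so $\tau'$ is a CM point. The same is true of $\tau$. Define the finite sum over these pairs
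$$I_k(s,s')=\sum s(\tau,g)\,s'(\tau',g')\,\frac{\lambda^k}{\lambda-\lambda^{-1}}.$$
It is algebraic when $s$ and $s'$ are.

\begin{pr}\label{inter}
Suppose in addition that $s$ is $k$-balanced and $s'$ is $(-k)$-balanced. Let $\eta_i$ and $\eta_i'$ be dual bases of $\HH_k$ and $\HH_{-k}$. Then, with a universal sign,
$$I_k(s,s')=\pm\sum_iP(s,\eta_i)P(s',\eta'_i).$$
\end{pr}

\begin{proof}
Integration against $s\,d\tau$ on $C_s$ is a closed $(0,1)$-current $\delta_s$ of type $-k$. Along a branch it equals $\pm(2\pi i)^{-1}\db\big(s/(z_1-z_2)\big)$. We first construct a primitive near each cusp of $Y$.

The stabilizer of the cusp is generated by a lattice $\mathfrak m$ of translations and an element $\epsilon$ that expands $y_1$. The branches of $C_s$ at the cusp are $B(F)$-translates of the diagonal, and they form finitely many orbits under the stabilizer. Take one branch, move it to the diagonal, and let $\sum c(n)e(n\tau)$ be the function on it. For $y_1>y_2$ put
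$$m^0(z)=C\sum_{\nu\in\mathfrak m^\vee,\ \nu_1>\nu_2}c(\tr\nu)e(\nu z),\qquad C=\pm\frac{\operatorname{width}}{\operatorname{covol}(\mathfrak m)}.$$
For each value of $\tr\nu$ this is a geometric series. Summing it shows that $m^0$ is meromorphic on $\hp^2$, and that it equals $-C\sum_{\nu_1\le\nu_2}c(\tr\nu)e(\nu z)$ for $y_1<y_2$. It also shows that $\db m^0$ is the part of $\delta_s$ carried by the $\mathfrak m$-translates of the branch.

Let $r^0$ be the finite sum $C\sum_{-\nu\ge0}c(\tr\nu)e(\nu z)$. Let $m^+$ be $m^0$ minus the terms of $r^0$ with $\nu_1>\nu_2$, and let $m^-=m^++r^0$. Since $\tr\nu$ is bounded below, $m^+$ decays exponentially in $y_1$ when $y_1/y_2$ is large. Likewise $m^-$ decays in $y_2$ when $y_2/y_1$ is large. So
$$\sum_{h\ge0}m^+|\epsilon^h+\sum_{h<0}m^-|\epsilon^h$$
converges, and $\epsilon-1$ sends it to $r^0$. Add these series over the orbits of branches, and let $r$ be the sum of the $r^0$. For a formal expansion $W$ supported at our cusp, the constant term of $rW$ is a fixed multiple of $\Res(s,W)=0$. Hence $r=r'|(\epsilon-1)$ for a finite sum $r'$ of terms with $-\nu\ge0$. Subtracting $r'$ gives an invariant meromorphic function $m$ with $\db m=\delta_s$ near the cusp.

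Let $\rho$ be a monotone function of $y_1y_2$ that is $0$ below $T^2$ and $1$ above $2T^2$. Then $\delta_s^c=\delta_s-\db(\rho m)$ has compact support, and its compactly supported cohomology class does not depend on $T$. We claim that $\langle\delta_s^c,\eta\rangle=P(s,\eta)$. We must show that the integral of $\db\rho\wedge m\eta\wedge dz_1\wedge dz_2$ tends to $0$ as $T\to\infty$. Let $\eta$ be a $d\bar z_1$-form with Fourier coefficients $a(\nu)$. Unfold, and integrate over the real parts. Each orbit of branches contributes
$$\ll\sum_{\nu_1>0>\nu_2}|c(\tr\nu)a(-\nu)|\int_{y_1\gg T}e^{-4\pi\nu_1y_1}y_1^{k-1}dy_1,$$
which tends to $0$. The case of $d\bar z_2$ is symmetric.

Since $Y$ is complete, the cup product of two compactly supported classes is the cup product of their harmonic projections. So $\langle\delta_s^c,\delta_{s'}^c\rangle$ is, up to sign, the right side of the formula. The two currents were modified at different cusps, so their cup product is also a sum of residues at the intersection points. At the point given by $\gamma$, put $j_i=j(\gamma_i,\tau')$. The residue there is
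$$ss'\,\frac{j_1^{-1-k}j_2^{-1+k}}{j_1^{-2}-j_2^{-2}}=ss'\,\frac{\lambda^k}{\lambda-\lambda^{-1}}.$$
Summing over the intersection points gives $I_k(s,s')$.
\end{proof}

\subsection{Balanced cycles span}

Let $S$ be a finite set of primes containing those that divide $N$, and let $g_0\in\SL_2(\widehat\OO_F)$. Put
$$X=X(S,g_0)=\{g\in G_f:\ g_\ell\in\SL_2(\Q_\ell)g_0K_\ell\text{ for }\ell\in S\},\qquad X_0=\SL_2(\widehat\Z)g_0K.$$
In the next lemma $k$ is an indeterminate and $\zeta:F^\times/\Q^\times\to\C$ is a homomorphism. For $\gamma\in B(F)$ with diagonal $(a,a^{-1})$, we read the factor in \eqref{type} as $(a_1a_2)^{-1}e^{k\zeta(a)}$.

\begin{lm}\label{rigid}
For $g\in X/K$ let $W(z,g)$ be a formal series with coefficients in $\C((k))/\C[[k]]$, supported on the elements $\nu\ge0$ of a lattice. Assume:
\begin{enumerate}
\item \eqref{type} holds for $\gamma\in B(\Q)$, and if $g\in X_0$ it holds for all $\gamma\in B(F)$ sufficiently close to $1$ at $S$;
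\item either $kW=0$, or there are $a,b\in F^\times$ prime to $S$ with $\zeta(a)/\zeta(b)\notin\R$.
\end{enumerate}
If $\eta\in\HH_0$ satisfies $\Res(s,W)=k^{-1}P(s,\eta)$ for all cycles $s$ supported on $X$, then $\eta=0$.
\end{lm}

\begin{proof}
\emph{Step 1: modularity on the diagonal.} Let $\tilde\eta$ be the termwise primitive of $\eta$. For $\nu_1<0<\nu_2$, the primitive of $e^{2\pi i(\nu_1\bar z_1+\nu_2z_2)}y_1^{-1}d\bar z_1$ is taken to be $2i\,e(\nu z)\int_{y_1}^\infty e^{4\pi\nu_1y}dy/y$, and similarly for $d\bar z_2$.

On a modular curve we can solve $\db f=\eta$ in weight two, with $f=\tilde\eta+W'$ for Laurent series $W'$ at the cusps. Stokes' theorem gives $P(s,\eta)=-\Res(s,W')$. So $W+k^{-1}W'$, restricted to the diagonal, is orthogonal to all regular functions on the curve. By Serre duality it is the expansion of a weakly holomorphic form of weight two. Put $\Xi=k^{-1}\tilde\eta-W$. We conclude that, coefficient by coefficient in $k$, the restriction of $\Xi$ to the diagonal converges and satisfies
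\begin{equation}\label{diag}
\Xi(\gamma\tau,\gamma g)=j(\gamma,\tau)^2\,\Xi(\tau,g)\qquad(\gamma\in\SL_2(\Q),\ g\in X).
\end{equation}

\emph{Step 2: convergence.} In this step $W$ and $\Xi$ denote the coefficients of a fixed power $k^{-i}$. Put $\delta=1$ if $i=1$ and $\delta=0$ otherwise. Let $A(m)$ be the maximum of $|W(\nu,g)|$ over $\tr\nu\le m$ and $g\in X_0$. Implied constants will not depend on $i$.

Let $q$ be a large prime that is inert in $F$. Consider the cosets $g\,n(b/q)K$, where $g\in X_0$ is trivial at $q$ and $b\in\OO_{F,q}$ is not in $\Z_q+q\OO_{F,q}$. They are permuted by $\diag(q,1)^{-1}\SL_2(\Z)\diag(q,1)$, which acts on $b$ by M\"obius transformations. By (1), the series $W(z,g\,n(b/q))$ is a translate of $W(z,g)$. By \eqref{diag}, the functions $\Xi(\tau/q,g\,n(b/q))$ form a vector of weight two for $\SL_2(\Z)$ with a permutation representation.

Let $\mathcal B$ be the supremum of their absolute values on $\operatorname{Im}\tau\ge\sqrt3/2$. They are bounded by $v^{-2}\mathcal B$ on $\operatorname{Im}\tau=v\le1$, and the contribution of $\tilde\eta$ there is at most $\delta(q/v)^{O(1)}$. Taking $v=1/2$ shows that the coefficient of $e(n\tau)$ in the part coming from $W$ is at most $(4\mathcal B+\delta q^{O(1)})e^{\pi n}$. There are $O(q)$ exponents $n$ in each unit interval. So for a suitable $c$, the terms with $n>c\log q$ contribute at most $\mathcal B/2+\delta q^{O(1)}$ on $\operatorname{Im}\tau\ge\sqrt3/2$. It follows that $\mathcal B\le q^{O(1)}(\delta+A(cq\log q))$. Taking $v=q/m$ now bounds the coefficient of $e(m\tau/q)$, for $m\ge q$, by
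\begin{equation}\label{sample}
m^{O(1)}\big(\delta+A(cq\log q)\big).
\end{equation}

Write $F=\Q(\sqrt D)$. The exponents of trace $m$ have the form $\nu=m/2+h\sqrt D/N'$, with $N'$ fixed and $h$ an integer of size $O(m)$. Taking $b\in\Z_q^\times\sqrt D$, we see that \eqref{sample} bounds the Laurent polynomial $\sum_hW(\nu,g)x^h$ at all primitive $q$th roots of unity. Let $Q$ be a small multiple of $m/\log m$, so that $cq\log q\le m/2$ for $q\le2Q$. Then $O(\log m)$ inert primes in $[Q,2Q]$ supply more nodes than the degree. Let $\Phi$ be the product of their cyclotomic polynomials. On the unit circle $|\Phi|$ and $|\Phi'|$ are at most $e^{O(\log^2m)}$, and at the nodes $|\Phi'|\ge e^{-O(\log^2m)}$. Lagrange interpolation gives
$$A(m)\le e^{O(\log^2m)}\big(\delta+A(m/2)\big)\qquad(m\ge m_0).$$
So $A(m)\le e^{O(\log^3m)}(\delta+A(m_0))$, and $W(z,g)$ converges on $\hp^2$ for $g\in X_0$. For large $i$ we have $A(m_0)=0$, so only finitely many powers of $k$ occur on $X_0$.

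\emph{Step 3: modularity.} Let $\mathsf w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, let $g\in X_0$, and let $a\in F^\times$ be close to $1$ at $S$. Apply \eqref{diag} to $\mathsf w$ and $\diag(a,a^{-1})g$, and use (1). We get
\begin{equation}\label{lines}
(z_1z_2)^{-1}\Xi(\mathsf wz,\mathsf wg)=e^{2k\zeta(a)}\Xi(z,g)\quad\text{on the line }z_2=(a_1/a_2)^2z_1.
\end{equation}
The slopes of these lines are dense in $\R_{>0}$.

Suppose $\eta\ne0$. Let $k^{-r}$ be the most polar power occurring in $\Xi$ on $X_0$, and let $\Xi_r$ be its coefficient. The function $(z_1z_2)^{-1}\Xi_r(\mathsf wz,\mathsf wg)-\Xi_r(z,g)$ is holomorphic, because $\eta$ is modular. It vanishes on all the lines, so it is zero.

If $r\ge2$, the next coefficient of \eqref{lines} says that $\zeta(a)\Xi_r(z,g)$ agrees on each line with one continuous function of $z$. By (2) and Dirichlet's approximation theorem, there is a sequence of admissible $a$ with slopes tending to $1$ and $|\zeta(a)|\to\infty$. Multiplying it by any fixed admissible element shows that $\Xi_r$ vanishes on every line, a contradiction.

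So $r=1$ and $\db\Xi_1=\eta$. The function $\Xi_1(z,g_0)$ has type $0$ for the upper and lower unipotent matrices with entries in some nonzero ideal. These generate a subgroup of finite index in $\SL_2(\OO_F)$ by \cite{Vas}. By Koecher's principle $\Xi_1$ is bounded at every cusp of this subgroup. Stokes' theorem then gives $\langle\eta,\eta'\rangle=0$ for all $\eta'\in\HH_0$, contradicting $\eta\neq0$.
\end{proof}

\begin{pr}\label{span}
\begin{enumerate}
\item The functionals $P(s,\cdot)$, for algebraic $0$-balanced cycles $s$ supported on $X$, span the dual of $\HH_0$.
\item Suppose that $p\in S$ splits in $F$. For a suitable identification of $\C$ with $\C_p$ over $\Qb$, every functional on $\HH_0$ has the form $P(s_0,\cdot)$, where $s_0$ is $0$-balanced and supported on $X$, and has the following property. There are $(\pm\kappa)$-balanced cycles $s_{\pm\kappa}$, in a fixed finite dimensional space of cycles supported on $X$, that converge $p$-adically to $s_0$ as $\kappa\to0$.
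\end{enumerate}
\end{pr}

\begin{proof}
(1) Suppose $P(\cdot,\eta)$ kills these cycles. By linear algebra it equals $\Res(\cdot,W)$ on the cycles supported on $X$, for some formal expansion $W$ of type $0$. Lemma \ref{rigid}, applied to $k^{-1}W$, gives $\eta=0$.

(2) Take $\zeta(a)=\log_p(a_1/a_2)$. Choose $a,b$ prime to $S$ with $a_1/a_2$ and $b_1/b_2$ multiplicatively independent. Then $\zeta(a)/\zeta(b)$ is transcendental by \cite{Bru}, and we choose the identification so that it is not real.

Let $\mathcal R$ be the discrete valuation ring of germs of $\C_p$-analytic functions of $k$ at $0$. Let $\mathcal P$ be the $\mathcal R$-module with generators $(\nu,g)$, for $\nu\ge0$ and $g\in X/K$, and with the relations expressing \eqref{type} for $\gamma\in B(F)$ and $g,\gamma g\in X$. Homomorphisms out of $\mathcal P$ are formal expansions on $X$, and $\Res$ is induced by a linear map $\pi$ from cycles with coefficients in $\mathcal R$ to $\mathcal P$.

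If $g,\gamma g\in X$, the Iwasawa decomposition at $p$ shows that the diagonal entry $a$ of $\gamma$ has $|a_1/a_2|_p=1$. So $e^{k\zeta(a)}=(a_1/a_2)^k$ for $k=\pm\kappa$. Hence an element of $\ker\pi$ specializes to cycles $s_0,s_{\pm\kappa}$ as in the statement. Suppose $P(\cdot,\eta)$ kills all the $s_0$ obtained in this way. Then $k^{-1}P(\cdot,\eta)$, with values in $\mathcal R[1/k]/\mathcal R$, kills $\ker\pi$. This module is injective, so the map extends to $\mathcal P$. Lemma \ref{rigid} gives $\eta=0$.
\end{proof}

\section{Construction of the units}\label{units}

\subsection{Theta series}\label{theta}

Assume that $N$ is divisible by the discriminant of $E$ and by the conductor of $\chi$. Let $T$ be the torus of elements of norm one in $E/F$. Define a character $\xi_\kappa$ of $T(\A_f)$ by $\chi_\kappa(x)=\xi_\kappa(\bar x/x)$, so that $\xi_\kappa=\varrho^\kappa$ on $T(\Q)$. Integrals over $[T]=T(\Q)\backslash T(\A_f)$ use the probability measure. We write $j'=3-j$.

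Let $\V$ be $\A_{E,f}$ with a quadratic form $Q_F(x)=ax\bar x$, where the quadratic character of $E/F$ takes the value $-1$ on $a\in\A_{F,f}^\times$. For $j=1,2$ there is an $E$-line $V_j$ with finite adelic points $\V$ that is negative at $\sigma_j$ and positive at $\sigma_{j'}$. Choose $\sigma_i$-linear coordinates $x_i\in\C$ on $V_j\otimes\R$ in which the forms are $\mp|x_i|^2$. The group $G_f$ acts on the Schwartz space $\Sc(\V)$ by the Weil representation $\omega$ for the standard additive character $\psi$. The torus acts by $(t\phi)(x)=\phi(t^{-1}x)$. For $\phi\in\Sc(\V)^K$ define
$$\eta_{\kappa,j}(\phi)=(4\pi)^\kappa y_j^{\kappa-1}d\bar z_j\int_{[T]}\xi_\kappa(t)\sum_{x\in V_j}(\omega(g)t\phi)(x)\,(\bar x_1\bar x_2)^\kappa\,e^{2\pi i(|x_{j'}|^2z_{j'}-|x_j|^2\bar z_j)}\,dt.$$
Then $\eta_{\kappa,1}(\phi)\in\HH_\kappa$ and $\eta_{\kappa,2}(\phi)\in\HH_{-\kappa}$. The same definitions apply to $\phi'\in\Sc(-\V)^K$. We need two standard facts.

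First, as $\V$ and $\phi$ vary, these forms span a full eigenspace of the Hecke operators prime to $N$. This follows from the description of dihedral forms on $\SL_2$ in \cite{ST,LL} and from multiplicity one \cite{Ram}.

Second, the Rallis inner product formula \cite{GQT}, which here is the Rankin--Selberg formula for a binary theta series, gives
\begin{equation}\label{rallis}
\langle\eta_{\kappa,j}(\phi),\eta_{\kappa,j'}(\phi')\rangle=b_j\,c_j^\kappa\,\Lambda(\kappa)\prod_{v<\infty}Z_{v,\kappa}(\phi_v,\phi'_v).
\end{equation}
The local factors are
$$Z_{v,\kappa}(\phi_v,\phi_v')=\frac{\zeta_{F_v}(2)}{L_v(\chi_\kappa,1)}\int_{T_v}\xi_\kappa(t)\int_{\V_v}(t\phi_v)(x)\,\phi'_v(\bar x)\,dx\,dt,$$
and $b_j,c_j\in\Qb^\times$ do not depend on $\kappa\ge0$. To see the dependence on $\kappa$, note that each real place contributes $(4\pi)^\kappa\int_\C|x|^{2\kappa}e^{-4\pi|x|^2}dx=\kappa!/4$. The comparison of measures gives a constant in $\pi^{-2}\Qb^\times$, and \eqref{fe} converts $\pi^{-2}(\kappa!)^2L(\chi_\kappa,1)$ into $\Lambda(\kappa)$. Finally, the identifications with $\pm\V$ contribute the value of $\xi_\kappa$ at a fixed element.

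The factor $Z_{v,\kappa}$ is a perfect pairing on the local $\xi_\kappa$-coinvariants. At a split place these are unitary principal series, and $Z_{v,\kappa}$ is a rational function of the value of $\xi_\kappa$ at a uniformizer. At a nonsplit place they are semisimple and independent of $\kappa$. There the two local quadratic spaces give disjoint representations, since their Whittaker characters differ. So there is a Hecke operator $e_\V$ at the nonsplit places, with algebraic coefficients and independent of $\kappa$, that projects the eigenspace onto the part coming from $\V$.

From now on Schwartz functions take algebraic values. Let $t\in T(\Q_\ell)$ have $\xi_0(t)\ne1$. Replacing $\phi$ by $(1-t)\phi/(1-\xi_0(t)^{-1})$ does not change $\eta_{0,j}(\phi)$, and it makes every $\omega(g)\phi$ vanish where $x_\ell=0$. We always assume that this has been done at two primes $\ell\nmid Np$.

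\subsection{Borcherds products}

The rational quadratic space $(V_1,Q=\tr Q_F)$ has signature $(2,2)$. Let $\mathrm{Sh}$ be its tower of GSpin Shimura varieties over $\Q$. Let $\mathbf z_1\in\mathrm{Sh}$ be the CM point at which the $\sigma_1$-eigenline has Hodge type $(-1,1)$. Let $\mathbf z_2$ be its conjugate under an automorphism of $\Qb$ that carries $w_1$ to $w_2$. By \cite[Lemma 2.2]{BKY}, $\mathbf z_2$ is the corresponding point for $V_2$ and $\sigma_2$. We use it to identify the finite adelic points of $V_2$ with $\V$. When translating these points we replace $T$ by its inverse image in GSpin, without changing the notation.

We use the following theorem of Borcherds \cite{Bor} and Howard--Madapusi Pera \cite[Theorem A]{HM}. Let $f$ be a weakly holomorphic form of weight $1-n/2$ for a lattice of signature $(n,2)$, with sufficiently divisible integer coefficients $c(m,\mu)$ and with $c(0,0)=0$. Then its regularized theta lift is $-\log|\Psi_f|^2$ for a rational function $\Psi_f$ defined over $\Q$. The divisor of $\Psi_f$ is $\sum c(-m,\mu)\mathcal Z(m,\mu)$, and this remains true on the integral model at any prime where the lattice is self-dual.

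The spaces of such forms have integral bases \cite{McG}. So the theorem extends to algebraic $f$, with $\Psi_f$ a $\Qb$-linear combination of rational functions. Modulo locally constant functions, $\Psi_f$ is linear in $f$ and equivariant for the orthogonal group.

Locally constant functions disappear on averaging against $\xi_0$. Indeed, if $\xi_0$ factored through the action on connected components, it would be a character of the spinor similitude that is trivial on squares. This would force $\chi^2=1$.

For an algebraic cycle $s$, put $f(\tau)=\frac12\sum_gs(\tau,g)\,\omega(g)\phi$. Here $g$ runs over one orbit $\SL_2(\widehat\Z)g_iK/K$ in each double coset $H_fg_iK$ of the support. Write $\Psi_{s,\phi}=\Psi_f$. By the reciprocity law for CM points, the Artin symbol of an id\`ele $x$ of $E$ acts on the points $\mathbf z_jt$ by $t\mapsto(\bar x/x)t$. So there is a unique $u(s,\phi)\in(\Qb\otimes M^\times)^{\chi^{-1}}$ with
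$$w_j\,u(s,\phi)=\int_{[T]}\xi_0(t)\otimes\Psi_{s,\phi}(\mathbf z_jt)\,dt\qquad(j=1,2).$$
The points $\mathbf z_jt$ lie on no special divisor, because $x_j\ne0$ for all nonzero $x\in V_j$.

The isotropic linear forms $x_j-w\bar x_{j'}$, for $|w|<1$, define a disc through $\mathbf z_jt$ with coordinate $w$. The torus acts on $w$ by $\varrho$.

\begin{pr}\label{period}
We have $P(s,\eta_{0,j}(\phi))=-2i\log_ju(s,\phi)$. For $\kappa>0$,
$$P(s,\eta_{\kappa,j}(\phi))=-2i\int_{[T]}\xi_\kappa(t)\,(\partial_w^\kappa\log\Psi_{s,\phi})(\mathbf z_jt)\,dt.$$
\end{pr}
\begin{proof}
Put $v=\operatorname{Im}\tau$. On the disc, the term of the Siegel theta function indexed by $x$ is
$$v\,e(Q(x)\tau)\exp\Big(-4\pi v\frac{|x_j-w\bar x_{j'}|^2}{1-|w|^2}\Big).$$
Applying $\partial_w^\kappa$ at $w=0$ multiplies it by $(4\pi v\bar x_1\bar x_2)^\kappa$. After division by $v^2$, the result is the term indexed by $x$ in the restriction of $\eta_{\kappa,j}$ to the diagonal. The factor $2i$ comes from $d\bar\tau\wedge d\tau$.
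\end{proof}

\subsection{Valuations}

To show that balanced cycles give units we do not need to compute any local intersection multiplicity. It is enough to know the shape of the answer.

\begin{pr}\label{val}
Fix $\phi$, and let $v$ be a place of $M$ above a prime $\ell\in S$. There is a family $W_v$ of formal series on $X(S,g_0)$, satisfying condition (1) of Lemma \ref{rigid} with $k=0$, such that
$$\ord_vu(s,\phi)=\Res(s,W_v)$$
for all algebraic cycles $s$ supported on $X(S,g_0)$.
\end{pr}

\begin{proof}
We use a form of Borcherds' embedding trick. Choose an even lattice $L\subset V_1$ such that $\omega(g_0)\phi\in\C[\Delta]\otimes\Sc(\V^\ell)$, where $\Delta=L_\ell^\vee/L_\ell$. Take the representatives $g_i$ equal to $g_0$ at $\ell$. Then $f$ takes values in this space. Write its coefficients as $c_f(m)(\mu,x)$, and note that they vanish at $x=0$.

Embed $L$ primitively in an even unimodular lattice $L^\diamond$ of signature $(n,2)$, as we may by \cite{Nik}. Let $L'$ be the orthogonal complement, which is positive definite with $L_\ell'^\vee/L'_\ell\cong\Delta$. For each $\tau$, the theta map
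$$\Sc(L'\otimes\A_f^\ell)\longrightarrow\C[\Delta],\qquad\varphi\longmapsto\Big(\sum_{y\in L'_\Q,\ y\in\mu+L'_\ell}\varphi(y)e(Q(y)\tau)\Big)_\mu$$
is surjective, since $\varphi$ can be concentrated near any one vector $y$. By the noetherian property, a finite dimensional $\SL_2(\Z)$-stable subspace surjects for all $\tau$. This gives a surjection of vector bundles on the affine modular curve, and hence a surjection on weakly holomorphic sections. So $f$ is the contraction with this theta series of an algebraic form $f^\diamond$ for $L^\diamond_\Q$ that has level prime to $\ell$ and vanishes at $x=0$. The theta lift of $f^\diamond$ restricts to that of $f$. Thus $\Psi_{f^\diamond}$ restricts to $\Psi_f$ up to a locally constant function.

The point $\mathbf z_1$ extends to an integral point of the model for $L^\diamond$ at a place above $v$. Consider the special quasi-endomorphisms of the reduction of its Kuga--Satake variety. They form a positive definite rational space $V'\oplus L'_\Q$, and the level structure embeds $V'$ in $\V^\ell$. Only the elements of $L'_\Q$ lift to characteristic zero. The group $T(\Q)$ acts by quasi-isogenies and spans $E$, so $V'$ is an $E$-subspace. For nonzero $x\in V'$ and $a\in F^\times$, the number $\tr(aQ_F(x))$ is rational and $\tr(a^2Q_F(x))$ is positive. So $Q_F(x)$ is a totally positive element of $F$.

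Let $\Lambda_h$ be the $\Z_{(\ell)}$-lattice of special endomorphisms that lift modulo the $h$th power of the uniformizer. For $x\ne0$, the number of $h\ge1$ with $(x,y)\in\Lambda_h$ is finite. Since $L'$ lifts, this number depends only on $x$ and on the class $\mu\in\Delta$ of $y$. Call it $m(x,\mu)$. The formula for the divisor of $\Psi_{f^\diamond}$, summed over $y$, gives for $t\in T(\A_f^\ell)$
$$\ord\Psi_{f^\diamond}(\mathbf z_1t)=\sum_{0\ne x\in V',\ \mu\in\Delta}m(x,\mu)\,c_f(-Q(x))(\mu,t^{-1}x).$$
By weak approximation, the average over $[T]$ is an average over a finite subset of $T(\A_f^\ell)$ that depends only on $\phi$ and $L$. So the required formula holds with a constant multiple of
$$W_v(z,g)=\sum_t\xi_0(t)\sum_{x,\mu}m(x,\mu)\,(\omega(g)t\phi)(\mu,x)\,e(Q_F(x)z),\qquad g_\ell\in\SL_2(\Z_\ell)g_0K_\ell.$$

It remains to check equivariance. We have $m(ax,a\mu)=m(x,\mu)$ for $a\in\Z_{(\ell)}^\times$, and $Q(x)\equiv Q(\mu)\bmod\Z_\ell$ on the support of $m$. This gives \eqref{type} for $B(\Z_{(\ell)})$, so $W_v$ extends $B(\Q)$-equivariantly to $X(S,g_0)$. The exponents $Q_F(x)$ have bounded denominators at $\ell$, which gives \eqref{type} for $n(b)$ with $b$ small at $\ell$.

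Finally, the elements $\gamma\in T(\Q)$ close to $1$ at $\ell$ preserve every $\Lambda_h$ and fix $L'$. The differences $\gamma-1$ span a $\Z_{(\ell)}$-module containing some $\ell^c\OO_E$. So for $a\equiv1\bmod\ell^c$, the condition $(x,y)\in\Lambda_h$ implies $((a-1)x,0)\in\Lambda_h$. Applying this to $a$ and $a^{-1}$ gives $m(ax,\mu)=m(x,\mu)$. This is \eqref{type} for $\diag(a,a^{-1})$.
\end{proof}

\subsection{Proof of the complex formula}\label{complex}

Choose an odd prime $q_0\ne p$ that splits completely in $E$, and assume $q_0\mid N$. Let $S$ be the set of primes dividing $N$. Let $g_0$ be trivial away from $q_0$ and equal to $(1,h_0)$ at $q_0$, where $h_0\in\SL_2(\Z_{q_0})$ has no fixed point on $\mathbb P^1(\mathbb F_{q_0})$. From now on $s$ is supported on $X(S,1)$ and $s'$ on $X(S,g_0)$.

A cusp of $Y$ determines a point of $\mathbb P^1(\mathbb F_{q_0})^2$. The cusps of $C_s$ give diagonal points and those of $C_{s'}$ do not. So Proposition \ref{inter} applies to balanced cycles $As$ and $s'$, for any Hecke operator $A$ prime to $q_0$.

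Let $\Pi$ and $\Pi'$ be the $K$-invariants in the $\xi_0$-coinvariants of $\Sc(\V)$ and $\Sc(-\V)$. We take $N$ so divisible that they are nonzero. Choose $\phi_i$ and $\phi'_i$ representing bases that are dual under $\prod Z_{v,0}$, and put
\begin{equation}\label{eps}
\varepsilon(s,s')=\sum_iu(s,\phi_i)\otimes u(s',\phi_i').
\end{equation}
Put $R_\infty=\log_1\otimes\log_2-\log_2\otimes\log_1$, and define $R_p$ in the same way. Let $\HH^\V\subset\HH_0$ be the span of the forms $\eta_{0,j}(\phi_i)$. Let $e^\V$ be a Hecke operator prime to $q_0$, with algebraic coefficients, that projects $\HH_0$ onto $\HH^\V$.

\begin{thm}\label{stark}
The map $s\mapsto u(s,\cdot)$ sends the algebraic $0$-balanced cycles onto $\Hom(\Pi,\UU)$, and similarly for $s'$. There is $b\in\Qb^\times$ such that, for all such $s$ and $s'$,
$$I_0(e^\V s,s')\,L^*(\chi,0)=b\,R_\infty(\varepsilon(s,s')).$$
Moreover $b_2=-b_1$ in \eqref{rallis}, and $L^*(\chi,0)/R_\infty(\chi)$ is algebraic.
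\end{thm}

\begin{proof}
Let $\mathcal A$ and $\mathcal A'$ be the $\Qb$-spaces of functionals that these cycles define on $\HH^\V$ and $\HH^{-\V}$. By Proposition \ref{span} they span the dual spaces over $\C$. By Proposition \ref{inter} they pair into $\Qb$. So each is a $\Qb$-structure, of dimension $2\dim\Pi$. By Proposition \ref{period} and Lemma \ref{baker}, the map $s\mapsto u(s,\cdot)$ factors through an injection on $\mathcal A$.

Fix $\phi$ and a finite place $v$. The functional $s\mapsto\ord_vu(s,\phi)$ factors through $\mathcal A$. So it agrees on balanced cycles with $P(s,\eta)$ for some $\eta\in\HH^\V$. On arbitrary cycles the difference between the two has the form $\Res(s,W)$. Add the residue characteristic of $v$ to $S$. Then Proposition \ref{val} gives $P(s,\eta)=\Res(s,W+W_v)$, and Lemma \ref{rigid} gives $\eta=0$. So $u(s,\phi)\in\UU$ for balanced $s$. Surjectivity follows by counting dimensions.

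Propositions \ref{inter} and \ref{period} and formula \eqref{rallis} now give
$$I_0(e^\V s,s')\,\Lambda(0)=\pm4\big(b_1^{-1}\log_1\otimes\log_2+b_2^{-1}\log_2\otimes\log_1\big)(\varepsilon(s,s')).$$
Every tensor $u\otimes u'$ is a value of $\varepsilon$. If $b_2\ne-b_1$, then $\log_1(u)\log_2(u)/\Lambda(0)$ is a $\Qb$-valued quadratic form on $\UU$. It has a nontrivial zero, which contradicts Lemma \ref{baker}. So $b_2=-b_1$. Taking $\varepsilon=u_1\otimes u_2$ proves the last assertion, since $R_\infty(\chi)\ne0$.
\end{proof}

\section{Proof of the $p$-adic formula}\label{padic}

We now assume the hypotheses of Theorem \ref{main} and keep the setting of Section \ref{complex}. Let $p^r$ be the exact power of $p$ dividing $N$, and take $r\ge1$. We identify $\C$ with $\C_p$ as in Proposition \ref{span}, and we extend the constructions made for algebraic cycles by linearity. All limits in this section are $p$-adic.

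\subsection{The choice of Schwartz functions at $p$}

Let $\p_i$ be the prime of $F$ below $\PP_i$. Write $\V_{\p_i}=E_{\PP_i}\times E_{\overline\PP_i}$ with coordinates $(x_i,y_i)$. We may assume that $Q_F=x_iy_i$. The torus $T_{\p_i}=\Q_p^\times$ acts by $(tx_i,t^{-1}y_i)$, and $\xi_\kappa$ restricts to it as $\xi_{\kappa,i}=\chi_{\kappa,\overline\PP_i}$. The number $\xi_{\kappa,i}(p)$ has valuation $\kappa$. The root subgroup of $\mathrm{SO}(\V_p)$ for $\varrho$ is
$$\mathsf u(b):(x_1,y_1,x_2,y_2)\longmapsto(x_1+by_2,\ y_1,\ x_2-by_1,\ y_2).$$

Let $\hat\phi(y,y')=\int\phi(x,y)\psi(xy')dx$, with $\psi^{-1}$ in place of $\psi$ for $-\V$. This is a function of the row vector $v=(y,y')$. The group $\SL_2(\Q_p)$ acts on it by right translation, and the torus by $|t|\hat\phi(tv)$. The element $\mathsf u(b)$ acts by multiplication by $\psi(\mp b\det(v_1,v_2))$. Put
$$\hat\varphi_i^+=\xi_{0,i}^{-1}(y)\,1_{\Z_p^\times}(y)\,1_{p^r\Z_p}(y'),\qquad\hat\varphi_i^-=\xi_{0,i}^{-1}(y')\,1_{p^r\Z_p}(y)\,1_{\Z_p^\times}(y'),$$
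$$\phi_p=\varphi_1^+\otimes\varphi_2^-\in\Sc(\V_p),\qquad\phi_p'=\varphi_1^-\otimes\varphi_2^+\in\Sc(-\V_p).$$
For nonzero $\alpha_1,\alpha_2\in\Z_p$, let $n=\ord_p(\alpha_1\alpha_2)$. On $\HH_{\pm\kappa}$ define
$$U_\alpha=p^{n(\kappa-1)}[Kd_\alpha K],\qquad d_\alpha=\big(\diag(\alpha_1,\alpha_1^{-1}),\diag(\alpha_2^{-1},\alpha_2)\big).$$
This is the usual integral normalization in weight $\kappa+1$. Put $U=U_{(p,p)}$. Let $\T$ be the abstract ring generated by the $U_\alpha$ and the double cosets prime to $N$. We give $\T\otimes\C_p$ the supremum norm on coefficients.

\begin{lm}\label{local}
\begin{enumerate}
\item The theta series with component $\phi_p$ have $U_\alpha$-eigenvalue $p^{n\kappa}\xi_{\kappa,1}(\alpha_1)^{-1}\xi_{\kappa,2}(\alpha_2)^{-1}$, which is a unit. Those with component $\phi'_p$ have the same eigenvalue for the transpose of $U_\alpha$.
\item The functions $\phi_p$ and $\phi_p'$ are fixed by $\mathsf u(\Z_p)$ and killed by $\sum_{b\in p^{-1}\Z_p/\Z_p}\mathsf u(b)$.
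\item There are $b_0,c_0\in\Qb^\times$ with $Z_{\p_1,\kappa}Z_{\p_2,\kappa}(\phi_p,\phi_p')=b_0c_0^\kappa\,\EE(\chi_\kappa)$ for all $\kappa\ge0$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) The double coset of $\diag(\alpha,\alpha^{-1})$ sends $\hat\varphi^+$ to $v\mapsto\hat\varphi^+(\alpha v)$. This is $|\alpha|^{-1}$ times its translate by $\alpha\in T_{\p_i}$, and that translation multiplies a theta series by $\xi_{\kappa,i}(\alpha)^{-1}$. The case of $\varphi^-$ is symmetric.

(2) The determinant $\det(v_1,v_2)$ is a unit on the supports.

(3) By Fourier inversion, the inner integral in $Z_{\p_i,\kappa}$ is
$$|t|^{-1}\iint\hat\varphi^\pm(v)\hat\varphi^\mp(v')\psi(\det(v,v')/t)\,dv\,dv'.$$
Replace $t$ by $\det(v,v')/t$. Up to a constant independent of $\kappa$, the integral over the torus becomes
$$\sum_{h\in\Z}\int_{p^h\Z_p^\times}\xi_{\kappa,i}(t)^{-1}|t|\psi(t)\,d^\times t.$$
If $\xi_{0,i}$ is ramified, this is a fixed Gauss sum times a fixed power of $\xi_{\kappa,i}(p)$, and the local $L$-factor is $1$. Otherwise put $\beta=\chi_\kappa(\overline\PP_i)$. The sum is then $\frac p{p-1}(1-\beta)/(1-\beta^{-1}p^{-1})$. Multiplying by $L_{\p_i}(\chi_\kappa,1)^{-1}=(1-\beta/p)(1-\beta^{-1}/p)$ gives a constant times $(1-\beta)(1-\beta/p)$.
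\end{proof}

Let $\theta_\kappa:\T\to\OO_{\C_p}$ be the system of eigenvalues of these theta series. Then $\theta_\kappa\to\theta_0$ uniformly on $\T$. The Jacquet module at $\p_i$ has two distinct characters, even for $\kappa=0$, because $\xi_{0,i}^2\ne1$. So the generalized $\theta_\kappa$-eigenspace consists exactly of the theta series with component $\phi_p$.

From now on $\phi_i$ and $\phi_i'$ have components $\phi_p$ and $\phi'_p$, and they represent dual bases of the corresponding subspaces of $\Pi$ and $\Pi'$. We define $\varepsilon(s,s')$ by \eqref{eps} with these bases. The matrix $\big(\prod_{v\nmid p}Z_{v,\kappa}(\phi_h,\phi'_i)\big)_{h,i}$ converges to its value at $\kappa=0$, so it is invertible for small $\kappa$. The dimension of the $K$-invariants away from $p$ does not depend on $\kappa$. So the $\phi_i$ give a basis of the $\V$-part of the $\theta_\kappa$-eigenspace for all small $\kappa$.

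\subsection{The limit of the periods}

\begin{pr}\label{limit}
There is $\Omega_j\in\C_p^\times$ such that, for every cycle $s$ and every $\phi$ with component $\phi_p$,
$$\lim_{\kappa\to0}\Omega_j^\kappa\,P(s,\eta_{\kappa,j}(\phi))=-2i\log_{p,j}u(s,\phi).$$
The same holds for $-\V$ and $\phi'_p$, with another constant.
\end{pr}

\begin{proof}
We may assume that $s$ is algebraic. The lattice $\Z_p^4\subset\V_p$ is self-dual and stable under $T(\Z_p)$. Since $p$ splits completely, $\mathbf z_j$ is the canonical lift of an ordinary point on the corresponding smooth model. By Serre--Tate theory \cite{K81,Noo}, its deformation space is a formal torus. The cocharacter lattice is spanned by the root vectors of weight one for the Hodge cocharacter, and one of these roots is $\varrho$. Let $q$ be the coordinate on the corresponding subtorus. We use three standard consequences.

First, the Tate module on this subtorus is the extension with Kummer class $q$. So the disc $|q-1|<1$ lifts to a map $\iota$ into $\mathrm{Sh}/\mathsf u(\Z_p)$ with $\iota(1)=\mathbf z_j$. Multiplication of $q$ by the $p$th roots of unity corresponds to the action of $\mathsf u(p^{-1}\Z_p/\Z_p)$.

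Second, in a horizontal basis of de Rham cohomology, the Hodge filtration at $q$ is obtained from that at $1$ by the exponential of $\log q$ times a root vector for $\varrho$. Over $\C$ the same description holds with $w$ in place of $\log q$. The formal horizontal trivialization at $\mathbf z_j$ is defined over $\Qb$, and so is the root line. So $w$ and $\log q$ are constant multiples of one formal coordinate over $\Qb$. With $\mathcal D=q\,d/dq$, this gives $\mathcal D^\kappa\log\Psi=\Omega_j^\kappa\partial_w^\kappa\log\Psi$ at the CM point, for $\kappa>0$.

Third, the disc meets no special divisor. Indeed, a special endomorphism of the reduction would lift to the canonical lift, which has none.

Represent the average over $[T]$ by finitely many $t\in T(\A_f^p)$, and put $\mathcal G_t(q)=\log_p\Psi_{s,\phi}(\iota(q)t)$. This is defined, by the invariance in Lemma \ref{local}(2). A nowhere vanishing analytic function on the open disc is a constant times a unit of $\OO_{\C_p}[[q-1]]$. So $\mathcal D\mathcal G_t=\int_{\Z_p}q^x\,dm_t(x)$ for a bounded measure $m_t$.

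By Lemma \ref{local}(2), $p^{-1}\sum_{\zeta^p=1}\mathcal G_t(\zeta q)$ is a constant $C_t$ that depends only on the connected component of $\mathbf z_jt$. It follows that $m_t$ is supported on $\Z_p^\times$ and that $\mathcal G_t(q)=C_t+\int q^xx^{-1}dm_t$. Therefore
$$\mathcal D^\kappa\mathcal G_t(1)=\int_{\Z_p^\times}x^{\kappa-1}dm_t\longrightarrow\mathcal G_t(1)-C_t.$$
We have $\xi_\kappa(t)\to\xi_0(t)$, and the $C_t$ average to zero against $\xi_0$. The result now follows from Proposition \ref{period}.
\end{proof}

\subsection{The limit of the intersection numbers}

Take cycles $s_0,s_{\pm\kappa}$ on $X(S,1)$ and $s'_0,s'_{\pm\kappa}$ on $X(S,g_0)$ as in Proposition \ref{span}(2). For $k\in\{0,\pm\kappa\}$ and $A\in\T$, put
$$\mathcal J_k(A)=\lim_{h\to\infty}I_k\big(e_\V AU^{h!}s_k,\ s'_{-k}\big).$$
By Proposition \ref{inter} the limit exists, and $\mathcal J_k$ factors through the action of $\T$ on the ordinary part of $\HH_k$.

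\begin{pr}\label{split}
The functionals $\mathcal J_{\pm\kappa}$ are uniformly bounded, and $\mathcal J_\kappa+\mathcal J_{-\kappa}\to\mathcal J_0$ uniformly on $\T$.
\end{pr}

\begin{proof}
Consider the product of a double coset prime to $N$ and an operator $U_\alpha$ with $n\ge1$. At an intersection point, $\gamma$ lies in $\SL_2(\Q_p)K_pd_\alpha K_p\SL_2(\Q_p)$ at $p$. So $\gamma_1^{-1}\gamma_2$ is conjugate to
$$\diag(\alpha_1^{-1},\alpha_1)\,h\,\diag(\alpha_2^{-1},\alpha_2)\,h'\qquad\text{with }h\equiv h'\equiv1\bmod p.$$
Its trace has valuation $-n$. By \eqref{trace}, $\lambda$ lies in $\Q_p$ and has valuation $\pm n$. Including the normalization of $U_\alpha$, the weight of the point in $I_{\pm\kappa}$ is
$$\frac{p^{-n}}{\lambda-\lambda^{-1}}\,\big(p^n\lambda^{\pm1}\big)^\kappa.$$
The first factor is a unit, and it is the weight of the point in $I_0$. Exactly one of $p^n\lambda$ and $p^n\lambda^{-1}$ lies in $\Z_p^\times$, and the other lies in $p\Z_p$. So the sum of their $\kappa$th powers tends to $1$, uniformly in the point and in the operator.

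The weights multiply integral linear combinations of products of CM values of $e_\V s_k$ and $s'_{-k}$. A fixed multiple of an algebraic cycle is integral over $\Z[j]$, where $j$ is the modular invariant, so its CM values are $p$-adically bounded. Since $s_{\pm\kappa}\to s_0$ and $s'_{\pm\kappa}\to s'_0$ in finite dimensional spaces, both assertions follow from the ultrametric inequality.
\end{proof}

\subsection{The CM Hida family}

This is where we need $R_p(\chi)\ne0$. The argument is Ribet's method, as used in \cite{BD} for elliptic modular forms.

\begin{pr}\label{isolate}
There are elements $e_\kappa\in\T\otimes\C_p$, bounded as $\kappa\to0$, that project the ordinary part of $\HH_{\pm\kappa}$ onto its $\theta_\kappa$-eigenspace.
\end{pr}

\begin{proof}
Each ordinary system of eigenvalues comes by restriction from a holomorphic Hilbert eigenform on $\GL_2$ of parallel weight $\kappa+1$. After a twist by one of finitely many characters, this form is ordinary of bounded level. By Hida theory \cite{Hid,Wil}, the ordinary parts have bounded dimension, and these forms lie in finitely many families. So it suffices to show that the other systems stay at distance at least some $\delta>0$ from $\theta_\kappa$ on $\T$. We can then take for $e_\kappa$ a product of boundedly many factors $(A-\theta(A))/(\theta_\kappa(A)-\theta(A))$.

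Suppose not. Then one family contains a sequence of systems $\theta\ne\theta_\kappa$ that tend to $\theta_0$. After passing to a subsequence, their points converge to a point of weight one. Let $(\mathcal R,\mathfrak n)$ be the completed local ring of the normalized family there, and let $\rho:G_F\to\GL_2(\mathcal R)$ be its Galois representation \cite{Wil}. The adjoint of $\rho\bmod\mathfrak n$ is that of $\theta_0$. So $\rho|_{G_E}\equiv\alpha\oplus\alpha^c\bmod\mathfrak n$ with $\alpha/\alpha^c=\chi$.

At $\p_i$ the representation $\rho$ has its ordinary line. The ratio of the characters on the line and on the quotient is determined by the weight and the eigenvalues at $p$. For $\theta_\kappa$ this ratio is the $p$-adic character of $\chi_\kappa$ at $\overline\PP_i$, whose restriction to an open subgroup of inertia is the $\kappa$th power of the cyclotomic character. So the line reduces to the $\alpha$-line at $\overline\PP_i$ and to the $\alpha^c$-line at $\PP_i$.

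If $\rho|_{G_E}$ is reducible, each $\theta$ comes from a character of $G_E$ that differs from $\chi_\kappa$ by a character of finite order. These finite order characters have bounded conductor and tend to $1$, so they are eventually trivial. Then $\theta=\theta_\kappa$, a contradiction.

So $\rho|_{G_E}$ is irreducible. Diagonalize $\rho(g)$ for some $g\in G_E$ with $\chi(g)\ne1$. Let $\mathfrak n^h$ be the ideal generated by the off-diagonal entries of $\rho|_{G_E}$. Modulo $\mathfrak n^{h+1}$ these entries are cocycles with values in $\chi$ and $\chi^{-1}$. They vanish at $g$, they are not both zero, and $\Gal(E/F)$ exchanges their classes. So the class in $H^1(E,\chi)$ is nonzero. The ordinary line at $\PP_i$ is spanned by a vector $(x,1)$ with $x\in\mathfrak n$. Since $\chi_{\PP_i}\ne1$, its stability forces $x\in\mathfrak n^h$, and it makes the class trivial at $\PP_i$.

By class field theory and the finiteness of the class group, the class gives a nonzero $\chi$-equivariant homomorphism on $(\OO_M\otimes\Z_p)^\times$. It kills the global units and the factors above $\PP_1$ and $\PP_2$. Composing with an element of $\Gal(M/F)$ outside $\Gal(M/E)$ turns it into a nontrivial linear relation between $\log_{p,1}$ and $\log_{p,2}$ on $\UU$. This contradicts $R_p(\chi)\ne0$.
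\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $e_0\in\T\otimes\C_p$ project the ordinary part of $\HH_0$ onto its $\theta_0$-eigenspace. Put
$$J_1(\kappa)=\mathcal J_\kappa(e_\kappa),\qquad J_2(\kappa)=\mathcal J_{-\kappa}(e_\kappa),\qquad J=\mathcal J_0(e_0).$$
By Propositions \ref{split} and \ref{isolate}, the $J_j(\kappa)$ are bounded. Both $\theta_\kappa(e_0)$ and $\theta_0(e_\kappa)$ tend to $1$. So Proposition \ref{split}, applied to $e_0e_\kappa$, gives
\begin{equation}\label{sum}
J_1(\kappa)+J_2(\kappa)\longrightarrow J.
\end{equation}

Write $\varepsilon=\varepsilon(s_0,s_0')$. By Proposition \ref{span}(2) and Theorem \ref{stark}, we can arrange that $\varepsilon$ is any tensor $u\otimes u'$ with $u,u'\in\UU$. The computation in Theorem \ref{stark}, restricted to the $\theta_0$-eigenspace, gives
\begin{equation}\label{zero}
J\cdot L^*(\chi,0)=b\,R_\infty(\varepsilon).
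\end{equation}

We compute $J_j(\kappa)$ in the same way. By \eqref{rallis} and Lemma \ref{local}(3), the Gram matrix of the forms $\eta_{\kappa,j}(\phi_h)$ and $\eta_{\kappa,j'}(\phi'_i)$ is
$$b_j(c_0c_j)^\kappa\,\Lambda(\kappa)\,\frac{\EE(\chi_\kappa)}{\EE(\chi)}$$
times a matrix that tends to the identity. Use \eqref{interp} to replace $\EE(\chi_\kappa)\Lambda(\kappa)$ by the $p$-adic $L$-value, and apply Propositions \ref{inter} and \ref{limit}. Since $b_2=-b_1$, we obtain constants $C_j\in\C_p^\times$, independent of the cycles, such that
\begin{equation}\label{kap}
C_j^{-\kappa}J_j(\kappa)L_p(\chi_\kappa)\longrightarrow(-1)^{j-1}b\,W_p(\chi)\EE(\chi)\,(\log_{p,j}\otimes\log_{p,j'})(\varepsilon).
\end{equation}

We claim that $|C_1|=|C_2|=1$. First take $\varepsilon=u\otimes u$ with $\log_{p,1}(u)\log_{p,2}(u)\ne0$. The limits in \eqref{kap} are nonzero and the $J_j(\kappa)$ are bounded, so $|C_j|\le1$. Thus $C_j^\kappa$ tends to a limit $x_j\in\{0,1\}$. Here $J=0$ by \eqref{zero}, so \eqref{sum} and \eqref{kap} give $x_1=x_2$.

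Next take $\varepsilon=u_1\otimes u_2$, so that $J\ne0$. If $x_1=x_2=0$, then \eqref{sum} and \eqref{kap} give $|L_p(\chi_\kappa)|\ll c^\kappa$ for some real $c<1$. But $L_p(\chi_\kappa)$ is a nonzero analytic function of $\kappa$, by \eqref{fe} and \eqref{interp}. So at $\kappa=m!$ its absolute value is at least $p^{-O(m)}$. This is a contradiction, and the claim follows.

Keep $\varepsilon=u_1\otimes u_2$ and add the two formulas \eqref{kap}. By \eqref{sum},
$$J\cdot L_p(\chi)=b\,W_p(\chi)\EE(\chi)R_p(\chi).$$
Dividing by \eqref{zero} gives \eqref{maineq}. \qed

\begin{rem}
No comparison of the Serre--Tate periods with Katz's periods was needed. Their ratio enters only through $C_j^\kappa$, and the argument itself shows that $C_j$ is a $p$-adic unit.
\end{rem}

\end{document}
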